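# The Gromov–Hausdorff limit of a maximal Calabi–Yau degeneration is its essential skeleton

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rescaled Ricci-flat metrics on a polarized algebraic degeneration of Calabi–Yau manifolds converge in the Gromov–Hausdorff sense, without passing to a subsequence. For a maximal degeneration we prove that the limit is homeomorphic to the essential skeleton. This establishes the convergence and topological assertions of the Kontsevich–Soibelman and Gross–Wilson conjecture in every dimension. In particular, maximally degenerating simply connected Calabi–Yau threefolds collapse to a three-sphere.

## 1. Introduction

Let $X\to C\setminus\{0\}$ be a smooth projective morphism over a punctured smooth complex algebraic curve, with connected $n$-dimensional fibres $X_t$. Here $t$ is a coordinate at $0$. Assume that $K_X$ is trivial, and let $L$ be relatively ample. After a finite base change, which does not affect the question of convergence, we assume that $X$ has semistable reduction.

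Put $\lambda=-\log|t|^2$. Let $\omega_t$ be the Ricci-flat Kähler form in $\lambda^{-1}c_1(L)$, let $g_t=4\pi\,\omega_t(\cdot,J\cdot)$, and let $\mu_t$ be the volume measure normalized to mass one. The essential skeleton $S$ is a finite simplicial complex of dimension $m\le n$, carrying a natural probability measure $\mu$ (see §2). The degeneration is *maximal* if $m=n$.

Kontsevich–Soibelman [KS1, KS2], Gross–Wilson [GW] and Todorov conjectured the following for maximal degenerations; see also [LT, §1].

- (a) The spaces $(X_t,g_t)$ have a Gromov–Hausdorff limit as $t\to0$.
- (b) The limit is homeomorphic to $S$.
- (c) A dense open subset of the limit is an integral affine manifold with a real Monge–Ampère metric.
- (d) This subset can be chosen with complement of Hausdorff codimension at least two.

This conjecture motivates the theorem of Hashimoto–Ueda [HU], which reconstructs a general elliptic K3 surface from its collapsed limit.

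**Previous results.** The conjecture is known for abelian varieties and K3 surfaces, by Odaka–Oshima [OO], building on [GW]. Ouyang–Tian [OT] treat all degenerations of K3 metrics. Tosatti–Zhang [TZ] treat certain hyperkähler families obtained by rotating a Lagrangian fibration. For the Fermat family, Li [L1] proved (c) for subsequential limits.

In general, Li–Tosatti [LT] proved two-sided diameter bounds, so subsequential limits exist. Li [L3] proved convergence of the Kähler potentials. In 2026, Li [L4] and Blum–Liu [BL] proved the metric SYZ conjecture: the metrics are asymptotically semi-flat over an open subset $U\subset S$ of full measure. The set $U$ is usually disconnected, and these results do not determine distances through its complement. To our knowledge, (a) and (b) were open even for general maximal degenerations of quintic threefolds.

We prove (a) and (b).

**Theorem A.** *If $m\ge1$, then $(X_t,g_t,\mu_t)$ converges in the measured Gromov–Hausdorff sense as $t\to0$.*

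**Theorem B.** *If $m=n$, the limit is $(S,d,\mu)$, where $d$ is a metric on $S$ with the following properties.*

1. *There are $C,\alpha>0$ such that, in barycentric coordinates,*
$$C^{-1}|x-x'|^{1/\alpha}\le d(x,x')\le C|x-x'|^{1/2}.$$
*In particular, $d$ induces the usual topology of $S$.*
2. *On $U$, the metric $d$ is locally the distance of a smooth real Monge–Ampère metric.*
3. *$(S,d,\mu)$ is an $\mathrm{RCD}(0,n)$ space, and $\mu$ is a multiple of $n$-dimensional Hausdorff measure. The points having a tangent cone other than $\mathbb R^n$ form a set of Hausdorff codimension at least two.*

Kollár–Xu [KX] proved that $S$ is a three-sphere for a maximal degeneration of simply connected threefolds. For the family $z_0\cdots z_{n+1}+tF=0$ in $\mathbb P^{n+1}$, with $F$ general of degree $n+2$, the skeleton is the boundary of a simplex.

**Corollary.** *The Gromov–Hausdorff limit of any maximal degeneration of simply connected Calabi–Yau threefolds is homeomorphic to the three-sphere. The limit of the hypersurfaces above is homeomorphic to the $n$-sphere.*

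We do not prove (d). Theorem B(3) bounds the metric singular set, which can be smaller than the singular set of the affine structure. Theorem B uses the preprints [L4, BL]; Theorem A does not.

**Method.** The Monge–Ampère equation can be linearized with an error that is uniform under collapse (§4). Convergence of Monge–Ampère energies (§3) therefore forces convergence of Green operators, and these determine the distance.

For Theorem B we show that bounded limits of quasi-plurisubharmonic functions are Hölder continuous on the limit space (§5). This gives a map to $S$. Cohomological estimates and Stokes' theorem give its inverse (§6).

The use of extension theorems in §3 is close to [L3]. Section 5 draws on the almost-cone estimates of [CC1], the counting of scales in [CN], and the three-circle method of [Liu]. The comparison forms in §6 adapt a construction of [LT].

## 2. Setting and quoted results

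We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The Riemannian Laplacian is then $\Delta v=\operatorname{tr}_{\omega_t}dd^cv$, and $dd^cv\ge-A\omega_t$ means
$$\operatorname{Hess}v(\xi,\xi)+\operatorname{Hess}v(J\xi,J\xi)\ge-A|\xi|^2\quad\text{for all }\xi.\tag{2.1}$$
Along a sequence $t_i\to0$ we write $X_i,\omega_i,\mu_i$, and we pass to subsequences freely.

### The model

After a further base change and toroidal modification, and after replacing $L$ by a power, there is a semistable model $\mathcal X$ such that:

- $L$ extends to a relatively very ample bundle $\mathcal L$;
- every nonempty intersection of components of the central fibre $\sum_{j\in I}E_j$ is connected.

These operations preserve $S$ and rescale $g_t$ by a constant. Give $\mathcal L$ a Fubini–Study metric with curvature $\theta$, and put $\theta_t=\lambda^{-1}\theta|_{X_t}$.

Choose holomorphic volume forms $\Omega_t$ defining a section of the relative canonical bundle with divisor $\sum a_jE_j$, where $\min a_j=0$. The dual complex is a subcomplex of the standard simplex in $\mathbb R^I$. The skeleton $S$ is its subcomplex spanned by the vertices with $a_j=0$. Let $S^\circ$ be the union of the open $m$-faces of $S$.

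Using smooth Hermitian norms of the defining sections $s_{E_j}$, put
$$\rho_t=(\rho_j)_{j\in I}:X_t\to\mathbb R^I,\qquad \rho_j=-\lambda^{-1}\log|s_{E_j}|^2 .$$
These maps are uniformly bounded, and
$$-C\theta_t\le dd^c\rho_j\le C\theta_t.\tag{2.2}$$

### Tube charts

Let $\sigma$ be an $m$-face of $S$, with stratum $Y=E_0\cap\dots\cap E_m$. Let $Y^\circ\subset Y$ be the complement of the other components. Near a point of $Y^\circ$ take coordinates $(z_0,\dots,z_m,w)$ with $t=z_0\cdots z_m$ and $w$ in a polydisc $W\subset\mathbb C^{n-m}$. Set
$$z_j=e^{-\lambda\zeta_j/2},\qquad \zeta_j=x_j+iy_j\qquad(1\le j\le m).$$
For small $t$ this maps any given compact subset of $(\sigma^\circ+i\mathbb R^m)\times W$ to $X_t$, with period $4\pi/\lambda$ in each $y_j$. We call it a *tube chart*.

In a tube chart, $\rho_t\to x$ smoothly, $\theta_t$ has a potential tending to zero, and
$$(-2/\lambda)^m\,\Omega_t\longrightarrow a_\sigma(w)\,d\zeta\wedge dw\tag{2.3}$$
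with $a_\sigma$ nowhere zero.

By the volume computation of Boucksom–Jonsson [BJ], for every $\delta>0$ finitely many compact subsets of tube charts cover all but $\delta$ of $\mu_t$, for all small $t$. Moreover $(\rho_t)_*\mu_t\to\mu$, where $\mu$ is carried by $S^\circ$ and is a positive multiple of Lebesgue measure on each $m$-face. If $m=n$, this multiple is the same for all faces.

We say that functions $f_i$ on $X_i$ *converge to* a function $f$ on $S^\circ$ if they converge to $f(x)$ locally in measure in every tube chart. If the $f_i$ are also uniformly integrable, then $\int f_i\,d\mu_i\to\int f\,d\mu$.

### Results on degenerations

Let $\mathcal P_t$ be the set of smooth functions $\varphi$ on $X_t$ with $\theta_t+dd^c\varphi\ge0$.

**(F1)** [LT, Theorem 1.1]. If $m\ge1$, then $C^{-1}\le\operatorname{diam}(X_t,g_t)\le C$.

**(F2)** [L2, Theorems 1.3 and 1.4]. There are $c,C>0$ such that $\int e^{-c\varphi}d\mu_t\le C$ for all $\varphi\in\mathcal P_t$ with $\sup\varphi=0$. The potentials defined by $\omega_t=\theta_t+dd^c\varphi_t^{CY}$ and $\sup\varphi^{CY}_t=0$ are uniformly bounded.

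**(F3)** [L4, Theorems 1.6, 1.8 and §2.7], [BL]. If $m=n$, there are an open set $U\subset S^\circ$ with $\mu(U)=1$ and a smooth function $u$ on $U$, with $D^2u>0$ and $\det D^2u$ constant, such that
$$g_t\longrightarrow\bar g=\sum u_{jk}\,(dx_j\,dx_k+dy_j\,dy_k)$$
in $C^\infty_{\rm loc}$ in the tube charts over $U$.

**(F4)** If $m=n$, then $S$ is a union of $n$-faces, and each $(n-1)$-face lies in at most two of them. Any two $n$-faces containing a point $x$ are joined by a chain of $n$-faces containing $x$ in which consecutive members share an $(n-1)$-face.

For (F4), $S$ is the dual complex of a minimal dlt model and is a pseudomanifold [NX, §§3.3, 4.1]. The last assertion is Kollár's theorem that minimal log canonical centres are $\mathbb P^1$-linked [K, Theorem 4.40], applied to the Calabi–Yau pair on each stratum. These properties do not depend on the triangulation.

### Results on Ricci limits

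By (F1), every sequence $t_i\to0$ has a subsequence with a measured Gromov–Hausdorff limit $(Z,d,\nu)$. It is a compact $\mathrm{RCD}(0,2n)$ space, and $\nu$ has full support.

The eigenvalues $\ell_{k,i}$ of $-\Delta$ converge to those of $Z$. After passing to a subsequence, orthonormal eigenfunctions $h_{k,i}$ converge uniformly to an eigenbasis on $Z$ [CC2]. We also have the standard uniform bounds $\ell_{k,i}\ge ck^{1/n}$ and $\|h_{k,i}\|_\infty\le C\ell_{k,i}^{n/2}$ for $k\ge1$.

The Gaussian bounds of [JLZ] give, for the heat kernel $H_s$ of $Z$,
$$d(z,z')^2=-\lim_{s\to0}4s\log H_s(z,z').\tag{2.4}$$

## 3. Convergence of energies

In §§3–4 we assume only $m\ge1$.

**Lemma 3.1.** *Let $\varphi_i\in\mathcal P_{t_i}$ with $\sup\varphi_i=0$. A subsequence converges, in $L^1_{\rm loc}$ of every tube chart, to a function $\varphi_\infty\le0$ on $S^\circ$. This function is integrable and convex on each open face. On compact subsets of tube charts, $\limsup_i\sup(\varphi_i-\varphi_\infty)\le0$.*

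*Proof.* In a tube chart, $\varphi_i$ differs by $o(1)$ from a plurisubharmonic function, and is bounded in $L^1_{\rm loc}$ by (F2). So a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function. The limit is independent of $y$, because the periods tend to zero.

Changes of tube chart have the form $\zeta'=\zeta+O(1/\lambda)$, $w'=w'(w)+o(1)$. The limits therefore patch to a nonpositive plurisubharmonic function on $(\sigma^\circ+i\mathbb R^m)\times Y^\circ$.

Since $Y^\circ$ is Zariski open in a connected projective manifold, a plurisubharmonic function on it that is bounded above is constant. Thus the limit depends only on $x$, and so is convex and continuous. Integrability follows from (F2) and Fatou's lemma. The last assertion is Hartogs' lemma. ∎

The Monge–Ampère energy
$$\mathcal E_t(\varphi)=\frac1{(n+1)\int\theta_t^n}\sum_{j=0}^n\int_{X_t}\varphi\;\theta_t^j\wedge(\theta_t+dd^c\varphi)^{n-j}$$
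is increasing and concave on $\mathcal P_t$, and $\mathcal E_t(\varphi+c)=\mathcal E_t(\varphi)+c$.

Let $\tau^N=t$. Let $\mathcal H_k$ be the free $\mathbb C\{\tau\}$-module obtained by base change from the stalk at $0$ of the direct image of $\mathcal L^k$. For large $k$ its fibres are the spaces $H^0(X_t,\mathcal L^k)$, including at $t=0$. A *model potential* is a family
$$\psi=\frac1{k\lambda}\log\sum_l|s_l|^2\in\mathcal P_t,$$
where the $s_l$ form a basis of a submodule of finite colength in $\mathcal H_k$. Such a family is uniformly bounded.

In a tube chart, trivialize $\mathcal L$, eliminate $z_0$, and expand
$$s_l=\sum c_{l,j,\beta}(w)\,\tau^jz^\beta,\qquad \beta\in\mathbb Z^m .$$

**Lemma 3.2.** *As $\tau\to0$, the energy $\mathcal E_t(\psi)$ has a limit, and $\psi$ converges to the facewise convex function*
$$\psi_0(x)=-\frac1k\min\{\,j/N+\langle\beta,x\rangle: c_{l,j,\beta}\not\equiv0\,\}\le0 .$$

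*Proof.* For almost every $(x,w)$ a single term dominates each expansion. This gives the formula for $\psi_0$.

For the energy, take a normal crossing model over the $\tau$-disc that dominates $\mathcal X$ and on which the ideal $(s_l)$ is invertible. On it, the fibrewise form $\theta'=\theta+\lambda\,dd^c\psi$ is the restriction of a smooth form. The measures $\theta^j\wedge\theta'^{\,n-j}|_{X_t}$ converge weakly to the corresponding measure on the central fibre, counted with multiplicities.

The limit measure does not charge intersections of components. Near a point lying on just one component, $\psi$ tends uniformly to a constant. Since $\psi$ is bounded, every term of $\mathcal E_t(\psi)$ converges. ∎

Fix $f\in C^\infty(\mathbb R^I)$ and put $f_t=f\circ\rho_t-\int f\circ\rho_t\,d\mu_t$. For $\varepsilon$ so small that $|\varepsilon f_t|\le\frac12$ for all small $t$, define
$$\mathcal F_t(\varphi)=\mathcal E_t(\varphi)-\int\varphi\,(1+\varepsilon f_t)\,d\mu_t,\qquad e_t(\varepsilon)=\sup_{\mathcal P_t}\mathcal F_t .$$
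By concavity, the supremum is attained at Yau's solution of
$$(\theta_t+dd^c\varphi)^n=(1+\varepsilon f_t)\,\omega_t^n.\tag{3.1}$$

**Proposition 3.3.** *The limit $e(\varepsilon)=\lim_{t\to0}e_t(\varepsilon)$ exists.*

*Proof.* By Lemma 3.2, $\mathcal F_t(\psi)$ has a limit for every model potential $\psi$. Let $e(\varepsilon)$ be the supremum of these limits. Clearly $\liminf e_t(\varepsilon)\ge e(\varepsilon)$.

Choose $t_i$ realizing $\limsup e_t(\varepsilon)$, and maximizers $\varphi_i$ with supremum zero. By Lemma 3.1 we may assume $\varphi_i\to\varphi_\infty$. We construct one model potential that does almost as well as all the $\varphi_i$.

*Step 1: the model potential.* Fix $\delta>0$. Choose finitely many closed rational simplices in $S^\circ$, with union $P$, such that $\varphi_\infty$ oscillates by less than $\delta$ on each and $\int_{S^\circ\setminus P}|\varphi_\infty|\,d\mu<\delta$. For each vertex $x$ of these simplices, choose a rational number $r_x$ with
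$$\varphi_\infty(x)<r_x<\varphi_\infty(x)+\delta .$$
Let $N$ clear the denominators of all the $x$ and $r_x$, and choose roots $\tau_i$ of $t_i$. Take $k$ large and put $k'=k-n-1$.

For each vertex $x$ fix a tube chart and a closed polydisc $W'\subset W$. Let $T_x\subset X_t$ be the set where $|z_j|=|t|^{x_j}$ and $w\in W'$. For $s\in\mathcal H_k$ put
$$A_xs=\tau^{Nk'r_x}\,s(\tau;\tau^{Nx_1}\xi_1,\dots,\tau^{Nx_m}\xi_m,w),\qquad |\xi_j|=1,\ w\in W'.$$
This is a meromorphic germ in $\tau$, with values in the Banach space of continuous functions of $(\xi,w)$.

Let $M\subset\mathcal H_k$ be the submodule on which all the $A_xs$ are holomorphic. It has finite colength. Choose a basis $(s_l)$ of $M$, and let $\psi$ be the associated model potential.

Holomorphy of the $A_xs_l$ gives $\psi_0(x)\le k'r_x/k$, which is at most $\varphi_\infty(x)+2\delta$ for large $k$. By convexity, $\psi_0\le\varphi_\infty+3\delta$ on $P$. Since $\psi_0\le0$ everywhere, and the $\varphi_i$ are uniformly integrable by (F2),
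$$\lim_i\int(\psi-\varphi_i)(1+\varepsilon f_{t_i})\,d\mu_i\le5\delta.\tag{3.2}$$

*Step 2: a norm comparison.* The values at $\tau=0$ of the tuples $(s_l,(A_xs_l)_x)$ are linearly independent. Indeed, a constant linear combination with zero value is divisible by $\tau$ in $M$, and so is trivial.

The central fibre is reduced, so the coefficient norm in a basis of $\mathcal H_k$ is uniformly equivalent to the supremum norm on $X_t$. Hence, for small $\tau$, every $s=\sum c_ls_l(\tau)\in H^0(X_t,L^k)$ satisfies
$$\sum_l|c_l|^2\le C'\Big(\sup_{X_t}|s|^2+\sum_xe^{-k'\lambda r_x}\sup_{T_x}|s|^2\Big).\tag{3.3}$$
Here and below $C'$ may depend on all choices made so far, but not on $t$.

*Step 3: extension.* We use the following case of the Ohsawa–Takegoshi–Manivel theorem. Let $V$ be a smooth $n$-fold in projective space and $F$ a Hermitian line bundle with curvature at least $(n+1)\theta$. Then every element of a fibre of $K_V\otimes F$ extends to a global section whose $L^2$ norm is at most $C(n)$ times its pointwise norm. This is [D, Theorem 4.1], applied to $n$ general linear forms vanishing at the point with nearly orthonormal differentials there.

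The bundle $L^k$ with weight $e^{-k'\lambda\varphi_i}$ has curvature at least $(n+1)\theta$. Also $|\Omega_t|^2_\theta\le e^{C\lambda}$. So for every $z\in X_i$ there is $s\in H^0(X_i,L^k)$ with
$$|s(z)|^2=e^{k'\lambda\varphi_i(z)},\qquad \int|s|^2e^{-k'\lambda\varphi_i}\,|\Omega_t\wedge\bar\Omega_t|\le e^{C\lambda},$$
where $C$ is independent of $k$.

Apply the sub-mean value inequality on polydiscs of fixed radius in the local coordinates $(\log z_j,w)$ near the strata of the central fibre. On these, $|\Omega_t\wedge\bar\Omega_t|$ is at least $e^{-C\lambda}$ times Lebesgue measure. We have $\varphi_i\le0$ everywhere, and $\varphi_i\le r_x$ near $T_x$ for large $i$ by Lemma 3.1. So the right side of (3.3) is at most $C'e^{C\lambda}$.

By Cauchy–Schwarz, $e^{k'\lambda\varphi_i(z)}\le C'e^{C\lambda}e^{k\lambda\psi(z)}$. Therefore
$$\varphi_i\le\tfrac{k'}k\varphi_i\le\psi+C/k+o(1)\quad\text{on }X_i .$$
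Monotonicity of $\mathcal E_t$ and (3.2) now give
$$\limsup_i\mathcal F_{t_i}(\varphi_i)\le e(\varepsilon)+C/k+5\delta .$$
Let $k\to\infty$ and then $\delta\to0$. ∎

## 4. Proof of Theorem A

Let $G_t$ be the inverse of $-\Delta$ on functions of mean zero, and put
$$Q_t(f)=\int f_t\,G_tf_t\,d\mu_t .$$
Nonnegative Ricci curvature and the diameter bound give the standard estimate $\|G_tf_t\|_\infty\le C\|f_t\|_\infty$.

**Proposition 4.1.** *With $C$ independent of $t$,*
$$|e_t(\varepsilon)+e_t(-\varepsilon)-2e_t(0)-\varepsilon^2Q_t(f)|\le C|\varepsilon|^3 .$$
*Consequently $Q(f)=\lim_{t\to0}Q_t(f)$ exists.*

*Proof.* Write the solution of (3.1) as $\varphi_t^{CY}+v_\varepsilon$ with $\int v_\varepsilon\,d\mu_t=0$. It depends smoothly on $\varepsilon$. It is a critical point of $\mathcal F_t$, so
$$e_t'(\varepsilon)-e_t'(0)=-\int v_\varepsilon f_t\,d\mu_t=\int\Delta v_\varepsilon\;G_tf_t\,d\mu_t .$$
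The arithmetic–geometric mean inequality gives $1+\Delta v_\varepsilon/n\ge(1+\varepsilon f_t)^{1/n}$. Hence
$$\Delta v_\varepsilon\ge\log(1+\varepsilon f_t)\ge\varepsilon f_t-\varepsilon^2f_t^2 .$$
The function $\Delta v_\varepsilon-\varepsilon f_t$ has mean zero and is at least $-C\varepsilon^2$. Its $L^1$ norm is therefore at most $2C\varepsilon^2$.

Thus $e_t'(\varepsilon)-e_t'(0)=\varepsilon Q_t(f)+O(\varepsilon^2)$, uniformly in $t$. Integration gives the inequality. With Proposition 3.3 it implies $\limsup Q_t(f)-\liminf Q_t(f)\le2C|\varepsilon|$ for every small $\varepsilon\neq0$. ∎

**Lemma 4.2.** *Uniformly bounded $1$-Lipschitz functions $b_i$ on $X_i$ have a subsequence converging to a function on $S^\circ$. In tube charts the convergence is also weak in $W^{1,2}_{\rm loc}$.*

*Proof.* By Lemma 3.1, in a tube chart $\omega_i=dd^c\Phi_i$, where $\Phi_i$ converges in $L^1_{\rm loc}$ to a function of $x$. For a constant real vector field $\xi$,
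$$|\xi b_i|^2\le g_i(\xi,\xi)=\big(\xi^2+(J\xi)^2\big)\Phi_i .$$
The right side is nonnegative and converges as a distribution, so it is bounded in $L^1_{\rm loc}$. It tends to zero there when $\xi$ is a $w$-direction.

Rellich's theorem gives a limit independent of $w$, and periodicity makes it independent of $y$. The limits patch as in Lemma 3.1, since $Y^\circ$ is connected. ∎

*Proof of Theorem A.* Let $(Z,d,\nu)$ be a subsequential limit. Choose Borel $o(1)$-isometries $F_i:X_i\to Z$ with $(F_i)_*\mu_i\to\nu$.

Apply Lemma 4.2 to the distance functions from points approximating a countable dense subset of $Z$. The distances to that subset embed $Z$ in a Hilbert cube. So a subsequence of the $F_i$ converges, in the sense of §2, to a measurable map
$$p:S^\circ\to Z,\qquad p_*\mu=\nu .$$

Let $\ell_k$ and $h_k$, for $k\ge1$, be the positive eigenvalues and the corresponding eigenfunctions of $Z$. By spectral convergence,
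$$Q(f)=\lim_i\sum_{k\ge1}\frac1{\ell_{k,i}}\Big(\int f_{t_i}h_{k,i}\,d\mu_i\Big)^2=\sum_{k\ge1}\frac1{\ell_k}\Big(\int f\,(h_k\circ p)\,d\mu\Big)^2 .$$
The tails are uniformly small by Bessel's inequality and the lower bound on $\ell_{k,i}$.

Smooth functions are dense in $L^2(\mu)$. By Proposition 4.1, the operator
$$\mathcal G=\sum_{k\ge1}\ell_k^{-1}(h_k\circ p)\otimes(h_k\circ p)$$
on $L^2(\mu)$ is therefore independent of the sequence and of all choices.

The functions $h_k\circ p$ are orthonormal. Apply to $\mathcal G$ the function $\kappa\mapsto e^{-s/\kappa}$, extended by zero at zero. The resulting operator has kernel $H_s(p(x),p(x'))-1$. By (2.4), the function $d(p(x),p(x'))$ is independent of all choices, up to a $\mu\times\mu$-null set.

Let $(Z',d',\nu',p')$ be another limit. For $\mu^{\mathbb N}$-almost every sequence $(x_j)$, the points $p(x_j)$ and $p'(x_j)$ are equidistributed for $\nu$ and $\nu'$, hence dense, and have the same mutual distances. The correspondence $p(x_j)\mapsto p'(x_j)$ extends to a measure-preserving isometry. So all subsequential limits agree. ∎

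## 5. Hölder continuity of plurisubharmonic limits

From now on $m=n$. We keep $Z$, $F_i$ and $p$ from §4.

**Lemma 5.1.** *After modification on a null set, $p|_U$ is a locally isometric embedding of $(U,D^2u)$ onto a dense open subset of full measure in $Z$. The space $Z$ is $\mathrm{RCD}(0,n)$, and $\nu$ is a multiple of Hausdorff measure. The ratio*
$$\Theta(z,r)=r^{-n}\nu(B_r(z))$$
*is nonincreasing in $r$, and lies in $[C^{-1},C]$ for $r\le4$.*

*Proof.* Take a small Riemannian ball $B_{4r}(x)\Subset U$. By (F3), the part of $X_i$ over it is $(1+o(1))$-bilipschitz to
$$\big(B_{4r}(x)\times(\mathbb R/4\pi\lambda^{-1}\mathbb Z)^n,\ \bar g\big).$$
The fibres shrink to points. A path that starts over $B_r(x)$ and leaves this region has length at least $3r-o(1)$. Hence the $F_i$ converge locally uniformly over $U$, their limit $p$ is injective, and $p$ maps $B_r(x)$ isometrically onto $B_r(p(x))$. The image has full measure and is therefore dense.

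Identify $U$ with its image. On $U$ the measure $\nu$ is a constant multiple of Riemannian volume, because $\det D^2u$ is constant. So the Hessian and Laplacian of $Z$ are the Riemannian ones on $U$. It follows that $|\operatorname{Hess}b|^2\ge(\Delta b)^2/n$ almost everywhere, for test functions $b$.

The Bochner inequality with Hessian term [G2, Theorem 3.3.8] now gives the Bochner inequality of dimension $n$. Thus $Z$ is $\mathrm{RCD}(0,n)$ by [EKS].

Bishop–Gromov gives the monotonicity and lower bound for $\Theta$. For $z\in U$, the limit of $\Theta(z,r)$ as $r\to0$ is a fixed constant. This gives the upper bound on $U$, and by density everywhere. The two bounds imply that $Z\setminus U$ has zero $n$-dimensional Hausdorff measure, which proves the assertion about $\nu$. ∎

For $r\le1$, call $(z,r)$ *$\delta$-conical* if
$$\Theta(z,3r)-\Theta(z,4r)\le\delta .$$
When working at $(z,r)$ we multiply distances by $r^{-1}$, and the measures $\nu,\mu_i$ by $r^{-n}$. Balls $B_R$ are centred at $z$, or at points $z_i\in X_i$ tending to $z$. Constants are independent of $(z,r)$, although the meaning of "large $i$" may depend on it.

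**Lemma 5.2.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $(z,r)$ is $\delta$-conical, then after rescaling there are smooth functions $b_i$ on $X_i$ such that, for large $i$,*
$$|b_i-\tfrac12d(z_i,\cdot)^2|+|\Delta b_i-n|\le\varepsilon,\qquad|\nabla b_i|\le C\qquad\text{on }B_2,\tag{5.1}$$
$$\int_{B_2}\big(|\nabla b_i|^2-2b_i\big)^2d\mu_i\le\varepsilon,\tag{5.2}$$
$$\int_{B_1}\Big(|H_i\nabla b_i-\nabla b_i|^2+|H_iJ\nabla b_i|^2\Big)d\mu_i\le\varepsilon .\tag{5.3}$$
*Here $H_i$ is the Hessian of $b_i$, viewed as an endomorphism.*

*Proof.* *Step 1: a function on $Z$.* Put $R=d(z,\cdot)$. Fix a smooth nondecreasing function $\Gamma$ that equals $R^2/2$ on $[0,3]$ and is constant on $[4,\infty)$. Set
$$\beta=\Gamma(R),\qquad\gamma=\Gamma''+(n-1)\Gamma'/R .$$
Laplacian comparison in dimension $n$ [G1] gives $\Delta\beta=\gamma(R)\nu-\kappa$ for a nonnegative measure $\kappa$. Since $\int_3^4\gamma'(R)R^n\,dR=0$,
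$$\kappa(Z)=\int\gamma(R)\,d\nu=-\int_3^4\gamma'(R)R^n\,\Theta(z,R)\,dR\le C\delta .$$

Let $b=e^{s\Delta}\beta$ with $0<s\le1$. The functions $\beta$ and $\gamma(R)$ are uniformly Lipschitz, and the heat kernel is at most $Cs^{-n/2}$. Hence
$$|b-\beta|\le C\sqrt s,\qquad|\nabla b|\le C,\qquad|\Delta b-\gamma(R)|\le C\sqrt s+C\delta s^{-n/2}.$$
The measures $\Delta\beta$ and $\Delta b$ have bounded total variation, so
$$\int|\nabla(b-\beta)|^2d\nu=-\int(b-\beta)\,\Delta(b-\beta)\le C\sqrt s .$$
On $B_3$ we have $\gamma(R)=n$, and $|\nabla\beta|^2=2\beta$ almost everywhere.

*Step 2: transfer to $X_i$.* Put $b_i=e^{s\Delta}\Gamma(d(z_i,\cdot))$. Then $|\nabla b_i|\le C$. Spectral convergence gives $\Delta^kb_i\to\Delta^kb$ uniformly for each $k\ge0$. By (F3) and elliptic regularity, $b_i\to b(x)$ smoothly in tube charts over $U$.

Choosing first $s$ and then $\delta$, we obtain (5.1) and (5.2) with any prescribed $\varepsilon'\in(0,1)$ in place of $\varepsilon$.

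*Step 3: the Hessian.* Let $\eta$ be a fixed cutoff function of $b_i$, equal to $1$ on $B_1$ and supported in $B_2$. Since $g_i$ is Ricci-flat, Bochner's formula gives
$$\int\eta\,(|H_i|^2-\Delta b_i)=\frac12\int\Delta\eta\,(|\nabla b_i|^2-2b_i)+\int(\Delta b_i-n)\operatorname{div}(\eta\nabla b_i).$$
Therefore
$$\int\eta\,(|H_i|^2-n)\,d\mu_i\le C\sqrt{\varepsilon'} .\tag{5.4}$$

Over $U$, let $\Pi$ be the projection onto the $x$-directions along the $y$-directions. Let $\bar H$ be the $\bar g$-Hessian of $b(x)$. The slices $y=\text{const}$ are totally geodesic, so $\operatorname{tr}(\Pi\bar H)=\Delta b$. Thus, over $U\cap B_2$,
$$|\bar H-\Pi|^2=|\bar H|^2-2\Delta b+n\le|\bar H|^2-n+2\varepsilon' .$$

Choose a compact set $K\subset U$ with $\nu(Z\setminus K)<\varepsilon'$, and let $K_i\subset X_i$ be the region over it. By (5.4), for large $i$,
$$\int_{K_i}\eta\,|H_i-\Pi|^2d\mu_i+\int_{X_i\setminus K_i}\eta\,(|H_i|^2+1)\,d\mu_i\le C\sqrt{\varepsilon'} .$$
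We have $\Pi\nabla b=\nabla b$ and $\Pi J\nabla b=0$. So the integrand in (5.3) is at most $C|H_i-\Pi|^2+o(1)$ on $K_i$, and at most $C(|H_i|^2+1)$ elsewhere. This proves (5.3) when $\varepsilon'$ is small. ∎

For $A>0$, let $\mathcal V_A$ be the set of limits of uniformly bounded sequences of Lipschitz functions $v_i$ on $X_i$ with $dd^cv_i\ge-A\omega_i$. No uniform Lipschitz bound is assumed. We regard these limits as functions defined almost everywhere on $Z$, and write $\sup$ for the essential supremum. The class $\mathcal V_A$ is preserved by adding a constant and by taking the maximum with a constant. Also $c\mathcal V_A=\mathcal V_{cA}$ for $c>0$.

Since $\Delta v_i\ge-nA$, the $v_i$ have bounded Dirichlet energy. By stability of the energy [GMS], each $v\in\mathcal V_A$ lies in $W^{1,2}(Z)$ and satisfies $\Delta v\ge-nA$ weakly. Moser's mean value and weak Harnack inequalities therefore apply (see [BB], applied to $v+nAs^2/2$ on $Z\times\mathbb R$). For some $\varepsilon_0>0$ they read
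$$\sup_{B_r}v\le Cr^{-n}\int_{B_{2r}}v\,d\nu+CAr^2\qquad\text{if }v\ge0\text{ on }B_{2r},\tag{5.5}$$
$$\Big(r^{-n}\int_{B_r}(M-v)^{\varepsilon_0}d\nu\Big)^{1/\varepsilon_0}\le C\Big(M-\sup_{B_r}v+Ar^2\Big)\qquad\text{if }v\le M\text{ on }B_{4r}.\tag{5.6}$$

Bounded subharmonic functions need not be continuous. The next lemma uses the stronger condition (2.1), which makes the spherical means of $v$ almost convex in the radius at conical scales.

**Lemma 5.3.** *There are $a\in(0,\frac18)$ and $\delta>0$ with the following property. Suppose that $(z,r)$ is $\delta$-conical, $v\in\mathcal V_A$ and $Ar^2\le\delta$. If $0\le v\le1$ on $B_r(z)$ and $v=0$ on $B_{a^2r}(z)$, then $v\le\frac14$ on $B_{ar}(z)$.*

*Proof.* Rescale so that $r=1$ and $A\le\delta\le1$. We may assume $v_i\ge0$. Take a nonnegative $\phi\in C_c^\infty((0,1))$ and define $\chi$ by
$$\phi(R)=R^{n+1}\chi(R^2/2).$$
Let $b_i$ be given by Lemma 5.2, with $\varepsilon$ small in terms of $\phi$. Then $\chi(b_i)|_{B_1}$ is supported in a fixed smaller ball, and we extend it by zero. On that smaller ball, Caccioppoli's inequality gives $\int|\nabla v_i|^2d\mu_i\le C_\phi$ for large $i$, because $\limsup\int_{B_1}v_i^2\,d\mu_i\le C$.

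Put
$$\xi=\nabla b_i,\qquad T=\chi(b_i)\,(\xi\otimes\xi+J\xi\otimes J\xi).$$
Inequality (2.1) holds for $v_i$ in the sense of distributions. Testing it with $\chi(b_i)$ gives
$$\int\langle\nabla v_i,\operatorname{div}T\rangle\,d\mu_i\le C_\phi A .$$
The tensor $J$ is parallel, $\operatorname{div}(J\xi)=0$, and $(J\xi)b_i=0$. Hence
$$\operatorname{div}T=(\chi'|\xi|^2+\chi\Delta b_i)\,\xi+\chi\,(H_i\xi+JH_iJ\xi).$$
By Lemma 5.2 this differs by at most $C_\phi\sqrt\varepsilon$ in $L^2$ from $\chi_1(b_i)\xi$, where
$$\chi_1(b)=2b\chi'(b)+(n+1)\chi(b).$$
Integrating by parts again, and using (5.1) and (5.2), we get
$$\int v_i\,\big(2b_i\chi_1'(b_i)+n\chi_1(b_i)\big)\,d\mu_i\ge-C_\phi(A+\sqrt\varepsilon).$$
At $b=R^2/2$ we have $\phi'=R^n\chi_1$ and $\phi''=R^{n-1}(2b\chi_1'+n\chi_1)$. Using (5.1) and letting $i\to\infty$, we obtain
$$\int v\,\phi''(R)\,R^{1-n}\,d\nu\ge-C_\phi(A+\sqrt\varepsilon),\qquad R=d(z,\cdot).\tag{5.7}$$

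We now choose $\phi$. Take a smooth $\gamma\ge0$ supported in $(a^2/2,3a)$, with $\gamma\ge a^{-n}R^{n-1}$ on $[a^2,2a]$ and $\int\gamma\le C$. Solve $\phi_0''=-\gamma$ with $\phi_0(0)=\phi_0(1)=0$. Then $\phi_0\ge0$, and on $[\frac12,1]$ it equals $c(1-R)$, where $c=\int R\gamma\le Ca$.

Let $\phi$ be $\phi_0$ times a cutoff that equals $1$ on $[a^2,\frac12]$ and is independent of $a$ on $[\frac12,1]$. Since $v=0$ on $B_{a^2}$, inequality (5.7) gives
$$a^{-n}\int_{B_{2a}}v\,d\nu\le Ca+C_a(\delta+\sqrt\varepsilon),$$
with $C$ independent of $a$. By (5.5), $\sup_{B_a}v$ satisfies a bound of the same form. Choose $a$, then $\varepsilon$, then $\delta$ small. ∎

**Proposition 5.4.** *There is $\alpha>0$ such that every $v\in\mathcal V_A$ has an $\alpha$-Hölder continuous representative on $Z$.*

*Proof.* Fix $z\in Z$, and put
$$M_j=\sup_{B_{a^j}(z)}v,\qquad D_j=M_j-M_{j+1}.$$
The constants below may depend on $v$, but not on $z$.

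If $(z,a^j)$ is $\delta$-conical, apply Lemma 5.3 to
$$\frac{\max(v-M_{j+2},\,0)}{D_j+D_{j+1}+Aa^{2j}/\delta}.$$
This gives $D_{j+1}\le\frac13D_j+Ca^{2j}$.

At an arbitrary scale, apply (5.6) with $r=a^{j+1}$ and $M=M_j$. Since $M_j-v\ge D_{j+1}$ on $B_{a^{j+2}}(z)$, we get $D_{j+1}\le C(D_j+a^{2j})$.

The intervals $[3a^j,4a^j]$ are disjoint, and $\Theta$ is monotone and bounded. So at most $C/\delta$ of the scales fail to be $\delta$-conical. As $3a^2<1$, it follows that $D_j\le C3^{-j}$.

Put $v^*(z)=\lim_jM_j$, and define $\alpha$ by $a^\alpha=1/3$. Then
$$\sup_{B_r(z)}v\le v^*(z)+Cr^\alpha .$$
Thus $v^*(z')\le v^*(z)+C\,d(z,z')^\alpha$ for all $z,z'$. By symmetry, $v^*$ is Hölder continuous. By (5.6), $v=v^*$ at the Lebesgue points of $v$. ∎

**Corollary 5.5.** *There is an $\alpha$-Hölder map $q:Z\to S$ with $q\circ p=\mathrm{id}$ on $U$.*

*Proof.* Fix a small $c>0$. By (2.2) and (F2), the functions $-\varphi_t^{CY}$ and $c\rho_j-\varphi_t^{CY}$ are uniformly bounded and satisfy $dd^cv\ge-\omega_t$. By Lemma 3.1 they have limits in $\mathcal V_1$, and the difference of these limits is $cx_j$.

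So each barycentric coordinate $x_j$ extends from $U$ to a Hölder function on $Z$. The resulting map takes values in $S$, because $U$ is dense in $Z$. ∎

## 6. The inverse map and the proof of Theorem B

It remains to show that $p$ extends continuously to $S$.

Let $\Gamma$ be a smooth convex function on $\mathbb R^I$ with $|D\Gamma|\le1$. By (2.2) there is $C_0$, independent of $\Gamma$, such that
$$\omega':=C_0\theta_t+dd^c(\Gamma\circ\rho_t)\ge\frac i{2\pi}\sum_{j,k}\Gamma_{jk}\,\partial\rho_j\wedge\bar\partial\rho_k\ge0 .$$
The form $\omega'$ is cohomologous to $C_0\omega_t$, so
$$\int_{X_t}\frac{\omega'^{\,k}\wedge\omega_t^{n-k}}{\omega_t^n}\,d\mu_t=C_0^k\qquad(0\le k\le n).\tag{6.1}$$
Taking $\Gamma=(1+|x|^2)^{1/2}$ gives, for all choices of indices,
$$\int_{X_t}|\partial\rho_{j_1}\wedge\dots\wedge\partial\rho_{j_k}|^2\,d\mu_t\le C .\tag{6.2}$$

**Lemma 6.1.** *On each closed $n$-face $\sigma$, the map $p$ agrees almost everywhere with a $\frac12$-Hölder map $p_\sigma:\sigma\to Z$.*

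*Proof.* For $x_0\in\sigma$ and $r>0$, take $\Gamma=(r^2+|x-x_0|^2)^{1/2}$. Then $D^2\Gamma\ge c/r$ where $|x-x_0|\le r$. Use (6.1) with $k=n-1$, and pass to the limit over compact subsets of $U$. This gives
$$\int_{U\cap\sigma\cap\{|x-x_0|<r\}}\operatorname{tr}D^2u\;dx\le Cr^{n-1}.$$

Let $b=d(z,p(\cdot))$ with $z\in Z$. By Lemma 4.2, $b\in W^{1,2}_{\rm loc}(\sigma^\circ)$. By Lemma 5.1, $|Db|^2\le\operatorname{tr}D^2u$ almost everywhere on $U$. Since $U$ has full measure,
$$\int_{\sigma\cap\{|x-x_0|<r\}}|Db|^2\,dx\le Cr^{n-1}.$$
Morrey's Dirichlet growth theorem on the convex domain $\sigma^\circ$ shows that $b$ is $\frac12$-Hölder up to the boundary, uniformly in $z$. Letting $z$ range over a countable dense set proves the lemma. ∎

**Lemma 6.2.** *Each $(n-1)$-face $\sigma_0$ of $S$ lies in exactly two $n$-faces $\sigma,\sigma'$, and $p_\sigma=p_{\sigma'}$ on $\sigma_0$.*

*Proof.* The form $\Omega_t'=(-2/\lambda)^n\Omega_t$ is parallel. By (2.3) and (F3), its constant norm has a positive limit. For an $n$-form $\beta$ on $X_t$, define a function $\mathcal J(\beta)$ by $\beta^{n,0}=\mathcal J(\beta)\,\Omega_t'$. Then $|\mathcal J(\beta)|\le C|\beta^{n,0}|$. The integral $\int\mathcal J(\beta)\,d\mu_t$ is a multiple of $\int\beta\wedge\bar\Omega_t$, so it vanishes when $\beta$ is exact.

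Let $x_1,\dots,x_{n-1}$ be all but one of the barycentric coordinates of $\sigma_0$. Put
$$\vartheta=\eta\,dx_1\wedge\dots\wedge dx_{n-1},$$
where $\eta\in C_c^\infty(\mathbb R^I)$ has support meeting only those faces of $S$ that contain $\sigma_0$. Let $b_i$ be either the constant $1$ or the distance from points $z_i\to z$. Let $b$ be the corresponding function on $Z$. Then
$$\int_{X_i}\mathcal J\big(d(b_i\,\rho_{t_i}^*\vartheta)\big)\,d\mu_i=0 .$$

By (6.2) with $k=n-1$ and $k=n$, the integrands are bounded in $L^2(\mu_i)$. The limit can therefore be computed by exhausting the tube charts with compact sets. There $\rho_t\to x$ smoothly, (2.3) holds, and $b_i\to b\circ p$ weakly in $W^{1,2}$. We obtain
$$\sum_{\sigma\supset\sigma_0}c_\sigma\int_\sigma d\big((b\circ p_\sigma)\,\vartheta\big)=0 ,$$
with nonzero constants $c_\sigma$ independent of $b$ and $\eta$. Here we orient each $\sigma$ so that it induces a fixed orientation on $\sigma_0$.

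By the proof of Lemma 6.1, $b\circ p_\sigma$ is continuous on $\sigma$ and lies in $W^{1,2}(\sigma^\circ)$. Stokes' theorem applies, and since $\eta$ is arbitrary,
$$\sum_{\sigma\supset\sigma_0}c_\sigma\;b\circ p_\sigma=0\quad\text{on }\sigma_0 .$$
Taking $b=1$ gives $\sum c_\sigma=0$. By (F4) there are at most two terms, so there are exactly two, with opposite coefficients. Taking $b=d(z,\cdot)$ for all $z$ gives $p_\sigma=p_{\sigma'}$ on $\sigma_0$. ∎

*Proof of Theorem B.* By Lemma 6.2 and the chain property in (F4), the maps $p_\sigma$ agree on all intersections of faces. They define a $\frac12$-Hölder map $p:S\to Z$.

The continuous maps $q\circ p$ and $p\circ q$ are the identity on the dense sets $U$ and $p(U)$. So $p$ and $q$ are inverse homeomorphisms.

Transport the metric of $Z$ to $S$ by $p$. The measure $\nu$ corresponds to $\mu$. By the proof of Theorem A and continuity, the resulting metric $d$ does not depend on the sequence. The Hölder bounds for $p$ and $q$ give (1). Lemma 5.1 gives (2) and the first sentence of (3).

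For the last assertion, De Philippis–Gigli [DG] show that the metric singular set has codimension at least two unless some tangent cone is a half-space. In that case, by Bruè–Naber–Semola [BNS], an open subset of $Z$ is a topological manifold with nonempty boundary. At a boundary point $z$ we would have $H_n(Z,Z\setminus\{z\};\mathbb Z/2)=0$.

But by Lemma 6.2 the sum of the $n$-faces of $S$ is a cycle modulo $2$, and it has nonzero image in this local homology group at every point. So no tangent cone is a half-space. ∎
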